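\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\H}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\WP}{\mathbb P_g^{\rm WP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}

\title[Local Weyl law and the Tracy--Widom distribution]{Local Weyl law and the Tracy--Widom distribution\\ on hyperbolic surfaces}
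\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the fluctuations of the spectral gap of a Weil--Petersson random closed hyperbolic surface. As the genus $g$ tends to infinity, $(\pi^2g)^{2/3}(\frac14-\lambda_1)$ converges to the GOE Tracy--Widom distribution. Thus the proportion of surfaces with $\lambda_1>\frac14$ tends to $0.83\ldots$. The lowest eigenvalues converge jointly to the Airy$_1$ process, and their eigenfunctions to independent Gaussian waves, as Berry's model predicts. The proof rests on a local Weyl law at the scale of the level spacing near $\frac14$, and on an asymptotic for its variance. Both come from integration by parts on moduli space, along deformations concentrated near a point. The variance yields the loop equations of random matrix theory, which identify the limit by a theorem of Bourgade and Huang.
\end{abstract}
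\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a closed hyperbolic surface of genus $g$ and area $N:=4\pi(g-1)$. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be its Laplace eigenvalues, with real orthonormal eigenfunctions $\phi_j$. We draw $X$ from the Weil--Petersson probability measure $\WP$ on the moduli space $\cM_g$.

As $g\to\infty$, the gap $\lambda_1$ converges in probability to $\frac14$, the bottom of the spectrum of the hyperbolic plane \cite{AM25}. Random matrix theory predicts that the eigenvalues near $\frac14$ fluctuate like the extreme eigenvalues of a large real symmetric Gaussian matrix, cf.\ \cite[Question 1.3]{Mon26} and the discussion there. Our main result confirms this.

\begin{theorem}\label{thm:main}
Let $a_j:=(\pi^2(g-1))^{2/3}\left(\frac14-\lambda_j\right)$. For every fixed $n$, as $g\to\infty$, the vector $(a_1,\dots,a_n)$ converges in law under $\WP$ to the $n$ largest points of the Airy$_1$ point process. In particular, if $F_1$ is the GOE Tracy--Widom distribution function, then for all $t\in\mathbb R$
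\[
\lim_{g\to\infty}\WP\left(\lambda_1>\frac14-\frac{t}{(\pi^2g)^{2/3}}\right)=F_1(t),
\]
and $\WP(\lambda_1>\frac14)\to F_1(0)=0.83\ldots$.
\end{theorem}

\subsection*{Gaussian eigenfunction behaviour}
Berry's model \cite{Ber77} compares eigenfunctions with Gaussian waves. Meriaz \cite{Mer26} showed that it predicts the variance of the local Weyl law over a fixed energy window, which contains of the order of $g$ eigenvalues. At the bottom of the spectrum we verify the model for individual eigenfunctions, in the sense of \cite{ABL}. The \emph{Gaussian wave of energy $\frac14$} is the centred Gaussian field on $\H$ whose covariance is the Legendre function $P_{-1/2}(\cosh d(x,y))$.

\begin{theorem}\label{thm:berry}
Lift $\pm\sqrt N\phi_1,\dots,\pm\sqrt N\phi_n$, with independent uniform signs, to $\H$ around a uniformly random unit tangent vector of $X$. Jointly with Theorem \ref{thm:main}, these functions converge in law in $C^\infty(\H)$ to $n$ independent Gaussian waves of energy $\frac14$, which are independent of the Airy$_1$ process.
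\end{theorem}

\subsection*{Strategy}
The trace formula would need geodesics of length $g^{1/3}$ to resolve these scales. We work instead with the resolvent
\[
G_z(x,y)=\sum_{j\ge0}\frac{\phi_j(x)\phi_j(y)}{\lambda_j-z},
\]
whose imaginary part on the diagonal is a local Weyl law over a window of width $|\Im z|$. We write $G=K+E$, where $K$ is the contribution of geodesic arcs of length up to about $\frac9{10}\log N$, and we study the remainder $E$.

\subsection*{Short arcs}
Typically, any two points of $X$ are joined by at most $(\log g)^C$ such arcs. We prove this in Section \ref{sec:arcs} by following the topology filled by the arcs, in the manner of the exploring loops of \cite{Mer26}.

\subsection*{Local deformations}
To each unit tangent vector of $X$ we attach a tangent vector to $\cM_g$, which deforms the metric mainly near that point. Its Weil--Petersson divergence vanishes up to the effect of short loops. Superposing these deformations over a large circle about $x$, we obtain a vector field whose divergence contains the term $E(x,y)$. Integration by parts then gives identities for the moments of $E$. Section \ref{sec:def} contains this construction, which is the main new tool.

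\subsection*{The local law and its variance}
These identities, combined with mixing on $X$, give $\sup|E|\le N^{-1/3+\eps}$ near the edge (Section \ref{sec:local}). They also give the covariance of $E$ over windows which contain a bounded number of eigenvalues, and it is that of a sum of independent Gaussian waves (Proposition \ref{prop:wick}). One more integration by parts turns this covariance into the loop equations of the Airy$_1$ process (Section \ref{sec:var}).

\subsection*{Related works}
Mirzakhani \cite{Mir13} proved that Weil--Petersson surfaces have a uniform spectral gap. The bound was raised to $\frac3{16}-\eps$ by Wu--Xue \cite{WX22} and Lipnowski--Wright \cite{LW24}, to $\frac14-\eps$ by Anantharaman--Monk \cite{AM25}, and to $\frac14-O(g^{-c})$ by Hide--Macera--Thomas \cite{HMT25}; see \cite{H+26} for surfaces with cusps. Closed surfaces of large genus with $\lambda_1\to\frac14$ were first constructed by Hide--Magee \cite{HM23}. These results give neither the order nor the sign of $\lambda_1-\frac14$. Among them we use only the bound $\frac3{16}-\eps$.

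For fixed windows, the variances of the eigenvalue count and of the local Weyl law were computed by Rudnick \cite{Rud23} and Meriaz \cite{Mer26}. Kim--Tao \cite{KT26} obtained polynomial bounds for eigenvalues and eigenfunctions of random covers.

For random regular graphs, the analogue of Theorem \ref{thm:main} is due to Huang--McKenzie--Yau \cite{HMY24}. That of Theorem \ref{thm:berry} is due to He--Huang--Yau \cite{HHY25}, following Backhausz--Szegedy \cite{BS19}. Our deformations take the place of the edge switchings of \cite{HMY24}. The route from a local law through loop equations to universality is that of \cite{HMY24} and of Bourgade--Huang \cite{BH26}, whose convergence criterion we use as an input. We also borrow the continuity argument for local laws \cite{ESY09}, and the use of loop equations to bound moments \cite{BMP22}.

\subsection*{Plan of the paper}
\begin{itemize}
\item[(i)] Section \ref{sec:pre} fixes notation and states the results we quote.
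\item[(ii)] Section \ref{sec:stat} reduces Theorem \ref{thm:main} to three propositions.
\item[(iii)] Section \ref{sec:arcs} counts short arcs.
\item[(iv)] Section \ref{sec:def} constructs the vector fields.
\item[(v)] Section \ref{sec:local} proves the local law.
\item[(vi)] Section \ref{sec:var} computes the variance and derives the loop equations.
\end{itemize}
Theorem \ref{thm:berry} is proved in Appendix \ref{app}.

\section{Preliminaries and definitions}\label{sec:pre}
The genus is always large. We write $A\ll B$ for $A=O(B)$, and $A\lesssim B$ or $A=\tO(B)$ for $A\ll(\log N)^CB$. Implied constants may depend on fixed parameters, such as the order of a moment. Constants $c,C>0$ in exponents of $N$ are absolute unless a dependence is indicated. We use three lengths,
\[
L:=\tfrac9{10}\log N,\qquad R:=\tfrac1{100}\log N,\qquad \rho:=R/32 .
\]

\subsection{Hyperbolic space and hyperbolic surfaces}
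Write $X=\Gamma\backslash\H$, with metric $\mathsf g$ and Laplacian $\Delta\ge0$. Fix an origin $o\in\H$ and polar coordinates $(r,\theta)$. We identify ${\rm PSL}_2(\mathbb R)$ with $T^1\H$, call its elements \emph{frames}, and normalise Haar measure so that it projects to area. \emph{The letter $w$ denotes the basepoint $\xi o$ whenever a frame $\xi$ is present.}

For a kernel $H$ we put $H_x:=H(x,\cdot)$. A radial function $f(r)$ is also viewed as the kernel $f(d(x,y))$. The \emph{space average} of a function invariant under the diagonal action of $\Gamma$ is
\[
\av{H(x_1,\dots,x_n)}:=\frac1N\int_{T^1X}H(\omega x_1,\dots,\omega x_n)\,d\omega ,
\]
and we use the same brackets for the mean of a function on $T^1X$. For $n=2$ the average $\av H$ is a radial kernel. Since triangles are thin,
\begin{equation}\label{eq:area}
\area\big(B(x,a)\cap B(y,b)\big)\ll e^{(a+b-d(x,y))/2}.
\end{equation}

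\subsection{Radial kernels}
Write $z=s(1-s)$. Unless stated otherwise, $\frac12<\Re s\le0.91$ and $|\Im s|\le0.01$. Let $P^\lambda$ be the radial eigenfunction with eigenvalue $\lambda$ and $P^\lambda(0)=1$, and set $P:=P^z$. Thus $\av{\phi_i\otimes\phi_j}=\delta_{ij}P^{\lambda_j}/N$. Let $Q(r):=\frac1{2\pi}Q_{s-1}(\cosh r)$ be the kernel of $(\Delta-z)^{-1}$ on $\H$. It is holomorphic in $\Re s>0$.

We use the following classical facts. The function $P$ and its derivatives are $O((1+r)e^{-(1-\Re s)r})$. For $r\ge1$ one has $Q=c(s)e^{-sr}(1+O(e^{-2r}))$ with $c(s)\neq0$, and this may be differentiated in $r$ and $s$. The function $Q+\frac1{2\pi}\log r$ is $C^1$ at $o$, with value ${\rm const}-\frac1{2\pi}\digamma(s)$, where $\digamma$ is the digamma function. Finally, if $Q^*$ denotes $Q$ with $s$ replaced by $1-s$, then
\begin{equation}\label{eq:tau}
2\pi\sinh r\,(QP'-Q'P)=1,\qquad Q^*=Q+\tau P,\qquad \tau:=\tfrac12\tan\pi(s-\tfrac12).
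\end{equation}

\begin{lemma}\label{lem:ode}
Let $u$ be radial and continuous. Suppose that $\mu=(\Delta-z)u$ is a measure with $|\mu|(B(o,t))\le a\area B(o,t)$ for all $t$. Then $u-u(0)P$ and its derivative are $O((1+r)a)$.
\end{lemma}
\begin{proof}
Variation of constants gives $u(r)-u(0)P(r)=\int_{B(o,r)}(Q(r)P_o-P(r)Q_o)\,d\mu$. Now insert the bounds above.
\end{proof}

\subsection{Mixing}
Suppose $\lambda_1\ge0.16$. Then the matrix coefficients of ${\rm SO}_2$-finite vectors in each irreducible constituent of $L^2_0(T^1X)$ are $O(e^{-r/5})$. Hence the third tensor power of $L^2_0(T^1X)$ embeds in a multiple of the regular representation. By the Kunze--Stein inequality, all matrix coefficients of unit vectors are then uniformly bounded in $L^8$ (cf.\ \cite[Ch.\ 5]{GN10}). Equivalently,
\begin{equation}\label{eq:mix}
\Big\|\int f(\xi)\big(F(\,\cdot\,\xi)-\av F\big)d\xi\Big\|_{L^2(T^1X)}\ll\|f\|_{8/7}\,\|F\|_{L^2(T^1X)} .
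\end{equation}
This remains true when $F$ takes values in a Hilbert space.

\subsection{Moduli spaces and the Weil--Petersson volume}\label{sub:wp}
Tangent vectors to $\cM_g$ are traceless, divergence-free symmetric $2$-tensors, or \emph{TT tensors}. Up to a constant, the Weil--Petersson metric is their $L^2$ inner product \cite{Tro92}, and $\WP$ is its normalised Riemannian volume. The following hold with $\WP$-probability tending to $1$.
\begin{itemize}
\item[(W1)] $\lambda_1\ge0.18$ \cite{WX22,LW24}, and $\sys X\ge1/\log N$ \cite{Mir13}.
\item[(W2)] All primitive closed geodesics of length $\le L$ are simple. At each point, all geodesic loops of length $\le2L/5$ are powers of one loop \cite{MT22}.
\end{itemize}
We also use Mirzakhani's integration formula \cite{Mir07}, together with two volume bounds \cite{Mir13,NWX23}. The first is $V_{g,n}(\vec x)\le V_{g,n}\prod_i\frac{\sinh(x_i/2)}{x_i/2}$. The second is $\sum\prod_iV_{g_i,n_i}\ll_l g^{-l}V_g$, where the sum runs over the topological types of the complement of a connected subsurface of Euler characteristic $-l$. Since the volume of the subsurface itself is polynomial in its boundary lengths, they give:
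\begin{itemize}
\item[(W3)] The expectation of $\sum e^{-\ell}$, over simple closed geodesics of length $\ell\le L$, is $O(L)$. For fixed $l\ge1$, the expected number of connected embedded subsurfaces with $\chi=-l$ and geodesic boundary of total length $\le t$ is $O((1+t)^{C(l)}e^{t/2}g^{-l})$.
\end{itemize}

\subsection{Loop equations}
A Nevanlinna function $S$ is \emph{particle-generated} if its representing measure is a locally finite sum of unit masses. We extend it by $S(\bar\zeta)=\overline{S(\zeta)}$, and set
\[
\mathcal L_n(S):=\big(S'(\zeta_1)+S(\zeta_1)^2-\zeta_1\big)\prod_{j=2}^nS(\zeta_j)+2\sum_{j=2}^n\partial_{\zeta_j}\frac{S(\zeta_1)-S(\zeta_j)}{\zeta_1-\zeta_j}\prod_{l\ne1,j}S(\zeta_l).
\]
\begin{theorem}[{Bourgade--Huang \cite[Theorem 1.12]{BH26}}, case $\beta=1$]\label{thm:BH}
Let $S_N$ be random particle-generated Nevanlinna functions whose values have finite moments of all orders. Suppose that $\E\mathcal L_n(S_N)\to0$ for every $n\geq1$, uniformly for $\zeta_1,\dots,\zeta_n$ in compact subsets of $\mathbb C\setminus\mathbb R$. Then the particles converge in law, for the vague topology, to the Airy$_1$ point process.
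\end{theorem}
Here the Airy$_1$ process has density $\sim\sqrt{|x|}/\pi$ as $x\to-\infty$. Its points are distinct, and the largest has law $F_1$.

\section{The resolvent statistic}\label{sec:stat}
We now define the objects of study and reduce Theorem \ref{thm:main} to three propositions.

\subsection{The probability space}
Define weights $e^{-2r}\le\varpi_1\le\varpi\le\Omega$ by
\[
\Omega(r):=e^{-2(r-L)_+},\qquad\varpi(r):=e^{-\min(r,L)/2}\Omega(r),\qquad\varpi_1:=\varpi^2/\Omega ,
\]
and put
\[
W(x,y):=\sum_{\gamma\in\Gamma}\varpi(x,\gamma y),\qquad\beta(x):=\sum_{\gamma\ne1}\varpi(x,\gamma x),\qquad\beta_1(x):=\sum_{\gamma\ne1}\varpi_1(x,\gamma x).
\]
The geometry of $X$ enters through the single quantity
\[
\cN:=\sup_{x,y}\sum_{\gamma\in\Gamma}\Omega(x,\gamma y)+e^L\av{\beta_1}.
\]
\begin{proposition}\label{prop:arcs}
There is $A\ge2$ such that $\WP(\cN\le\log^AN)\to1$.
\end{proposition}
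Conditioning on this event would create boundary terms, so we tilt the measure instead. Let
\[
U:=(\cN-\log^AN)_++(\log N)^2(0.18-\lambda_1)_+ .
\]
From now on, $\P$ and $\E$ refer to the probability measure proportional to $e^{-U}\WP$. By Proposition \ref{prop:arcs} and (W1), its total variation distance to $\WP$ tends to $0$. It therefore suffices to prove our theorems under $\P$.

An event is \emph{overwhelming} if its complement has probability $O(N^{-D})$ for every $D$. We write $Y\prec a$ if $\{|Y|\le N^\nu a\}$ is overwhelming for every $\nu>0$. The event
\[
\cG:=\{\cN\le2\log^AN,\ \lambda_1\ge0.16\}
\]
is overwhelming, and $\cN$ has an exponential tail beyond $2\log^AN$. Thus, for integrands of size $(N\cN)^{O(1)}$, we may discard the complement of any overwhelming event. \emph{Outside the proof of Proposition \ref{prop:arcs}, pointwise estimates are stated on $\cG$ unless we say otherwise.}

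\subsection{Pointwise local Weyl law}
Let $G=G_z$ be the kernel of $(\Delta-z)^{-1}$ on $X$, where $|\Im z|\ge1/N$. Fix a smooth $\chi_0$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\[
k(r):=\chi_0(r-L)Q(r),\qquad K(x,y):=\sum_\gamma k(x,\gamma y),\qquad E:=G-K,
\]
\[
\Lambda=\Lambda(z):=\sup|E|+N^{-2/5},\qquad E_{\rm av}:=\av{E(x,x)}.
\]
We have $(\Delta-z)k=\delta_o-k_0$, where $k_0$ is smooth and supported in $L\le r\le L+1$, with all derivatives $O(|e^{-sL}|)$. Writing $\hat k_0(\lambda)=\int_\H k_0P^\lambda$, we get
\begin{equation}\label{eq:Espec}
E=\sum_j\frac{\hat k_0(\lambda_j)}{\lambda_j-z}\,\phi_j\otimes\phi_j,\qquad|\nabla^l(\Delta-z)E|\lesssim e^{-L/2},\qquad|\nabla^lE|\ll\Lambda .
\end{equation}
The last bound is elliptic regularity; note that $e^{-L/2}\le N^{-1/20}\Lambda$. Off $\cG$, the kernel $E$ and its derivatives are $(N\cN)^{O(1)}$, because $\|G\|\le N$ and unit balls cover $X$ with multiplicity at most $\cN$. The same crude bound holds for all the integrands below. Taking $L^2$ norms of the kernels of $G_{-6}$ and $\nabla G_{-6}^2$, for which $s=3$, we also have
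\begin{equation}\label{eq:crude}
\sum_j(1+\lambda_j)^{-4}\big(\phi_j(x)^2+|\nabla\phi_j(x)|^2\big)\lesssim1 .
\end{equation}

\begin{proposition}[Local law]\label{prop:local}
Fix $0<\eps\le\frac1{100}$, and put $\eta:=N^{-2/3+\eps}$ and $\Psi:=(N\eta)^{-1}=N^{-1/3-\eps}$. Uniformly on the segment
\begin{equation}\label{eq:line}
z=\tfrac14-\kappa+i\eta,\qquad N^{-2/3+4\eps}\le\kappa\le0.16,
\end{equation}
we have $\Lambda(z)\prec\Psi$ and $\sup_x\Im G_z(x,x)\prec\Psi$. Moreover, the event $\lambda_1\ge\frac14-N^{-2/3+6\eps}$ is overwhelming.
\end{proposition}

\subsection{The trace}
On $\H\times\H$ let $G^\circ:=G-Q$, which is smooth near the diagonal. Define
\[
m(z):=\av{G^\circ(x,x)},\qquad M(z):=m(z)-\tfrac1{2\pi}\big(\digamma(s)-\digamma(\tfrac12)\big).
\]
Then $M(z)-M(-6)=N^{-1}\Tr(G_z-G_{-6})$, and $M(-6)$ is real. Since $\digamma'(\frac12)=\pi^2/2$,
\begin{equation}\label{eq:M}
M=m-\tau/2+O(|z-\tfrac14|),\qquad\tau^2/4=\tfrac{\pi^2}{16}(\tfrac14-z)+O(|z-\tfrac14|^2).
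\end{equation}
With $T:=(\pi N/4)^{2/3}=(\pi^2(g-1))^{2/3}$, the function
\[
S(\zeta):=-\frac NT\,M\Big(\frac14-\frac\zeta T\Big)
\]
is a particle-generated Nevanlinna function, with particles $a_j=T(\frac14-\lambda_j)$, $j\ge0$.

\begin{proposition}[Loop equations]\label{prop:loop}
There is $c>0$ such that for every $n$ there is $\delta>0$ with $\E\mathcal L_n(S)=O(N^{-c})$, uniformly for $|\zeta_j|\le N^\delta$ and $|\Im\zeta_j|\ge N^{-\delta}$.
\end{proposition}

Propositions \ref{prop:arcs}, \ref{prop:local} and \ref{prop:loop} are proved in Sections \ref{sec:arcs}, \ref{sec:local} and \ref{sec:var}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $a_0\to\infty$, Proposition \ref{prop:loop} and Theorem \ref{thm:BH} show that $\sum_{j\ge1}\delta_{a_j}$ converges vaguely in law to the Airy$_1$ process. It remains to show that $a_1$ does not escape to $+\infty$.

Let $\zeta=t+i$ with $1\le t\le N^\delta$ and $\delta$ small, and put $\Pi:=S(\zeta)^2-\zeta$. One of $|S\pm\sqrt\zeta|$ is at most $|\Pi|/\sqrt t$, so
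\[
\Im S\le t^{-1/2}(1+|\Pi|),\qquad|S|\ll t^{1/2}(1+|\Pi|)^{1/2}.
\]
Expand $\Pi\overline\Pi{}^2$ into monomials in $S(\zeta)$ and $S(\bar\zeta)$, and apply Proposition \ref{prop:loop} to each with $\zeta_1=\zeta$. Both $S'(\zeta)$ and the differentiated difference quotients are bounded by $\sum_j|a_j-\zeta|^{-2}=\Im S$. Hence
\[
\E|\Pi|^4\ll1+\E\big[(|\Pi|^3+|S||\Pi|^2)\Im S\big]\ll t^{-1/2}\,\E(1+|\Pi|)^4+\E(1+|\Pi|)^{7/2}.
\]
For $t$ above an absolute constant this gives $\E|\Pi|^4\ll1$, and so $\E(\Im S)^4\ll t^{-2}$. A particle in $[t,t+1]$ forces $\Im S\ge\frac12$. Summing over $t$, the probability of a particle in $[t_0,N^\delta]$ is $O(1/t_0)$. Finally, $a_1\le N^\delta$ is overwhelming by Proposition \ref{prop:local}.
\end{proof}

\section{Short arcs and their properties}\label{sec:arcs}
We prove Proposition \ref{prop:arcs}, and then collect the consequences of the bound on $\cN$. We shall use that a ball of radius $L+t$ in $\H$ is covered by $O(e^t)$ balls of radius $L$, centred on a net of the concentric ball of radius $t+1$.

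\subsection{Counting arcs}
Following \cite{Mer26}, the surface \emph{weakly filled} by a connected graph in $X$ is its regular neighbourhood, together with all complementary discs and cylinders. The second step below is close in spirit to the counting of geodesics in tangle-free subsurfaces in \cite{AM24}.

\begin{proof}[Proof of Proposition \ref{prop:arcs}]
Assume (W1) and (W2). As $e^{22L}=N^{19.8}$, by (W3) we may also assume that $X$ has no connected subsurface with $\chi=-20$ and geodesic boundary of length $\le44L$.

\emph{Step 1: the arcs lie in a small subsurface.} Fix $x,y\in X$, and consider the geodesic arcs from $x$ to $y$ of length $\le L$. Choose one, $c_0$. Given $c_0,\dots,c_j$, let $\Sigma_j$ be the surface which they weakly fill. If possible, choose $c_{j+1}$ which is not homotopic into $\Sigma_j$ with fixed endpoints. The complement of $\Sigma_j$ has no discs or cylinders, and $\Sigma_{j+1}$ does not deformation retract to $\Sigma_j$. Therefore $\chi(\Sigma_{j+1})<\chi(\Sigma_j)$, and $\chi(\Sigma_j)\le1-j$.

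Suppose that $\chi(\Sigma_j)\le-20$ for some $j$. The first such $j$ is at most $21$. Build the graph $c_0\cup\dots\cup c_j$ one edge at a time, keeping it connected. The Euler characteristic of the weakly filled surface equals that of the graph plus the number of complementary discs, so it drops by at most $1$ at each step. At some step it equals $-20$. The boundary curves are then essential and pairwise non-homotopic, and their geodesic representatives have total length $\le44L$. This was excluded.

So the process stops at some $\Sigma=\Sigma_j$ with $j\le20$ and $\chi(\Sigma)>-20$. Each of our arcs $c$ gives a different element $c\cdot\bar c_0$ of $\Gamma':=\pi_1(\Sigma,x)$, which moves the lift of $x$ by at most $2L$.

\emph{Step 2: counting in the subsurface.} We may assume $\Gamma'\neq1$. Let $x'$ be the projection of the lift of $x$ to the convex hull $\mathcal C$ of the limit set of $\Gamma'$. Our elements $\gamma$ satisfy $d(x',\gamma x')\le2L$ and $[x',\gamma x']\subset\mathcal C$. The image of $\mathcal C$ in $X$ is the geodesic representative of $\Sigma$, possibly a closed geodesic, and its unit neighbourhood has area $O(L)$. By the systole bound, this image is covered by $\tO(1)$ unit balls. We include $x'$ among the centres, and let $\mathcal P\subset\H$ be the set of all their lifts.

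By (W1) and (W2), a ball of radius $L/5$ contains $\tO(1)$ points of $\mathcal P$. Each $\gamma x'$ is reached from $x'$ by $20$ steps in $\mathcal P$ of length $\le L/5$. So there are $\tO(1)$ arcs. By the covering remark, the first term of $\cN$ is $\tO(1)$.

\emph{Step 3: the second term.} Loops longer than $L$ now contribute $\tO(e^{-L})$ to $\beta_1$. If $\gamma$ has translation length $\ell$, and $x$ is at distance $u$ from its axis, then
\begin{equation}\label{eq:fermi}
e^{d(x,\gamma x)/2}\ge2\sinh(\ell/2)\cosh u .
\end{equation}
We unfold and use Fermi coordinates, in which the area element is $\cosh u\,du\,dt$. The remaining loops contribute to $\int_X\beta_1$ at most a constant times $\sum_{\ell\le L}\sum_{n\ge1}\ell/\sinh^2(n\ell/2)\lesssim\sum_{\ell\le L}e^{-\ell}$, the sums being over primitive closed geodesics. By (W2), (W3) and Markov's inequality, the last sum is at most $L^2$ with probability tending to $1$. Then $\av{\beta_1}\lesssim e^{-L}$.
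\end{proof}

\subsection{The geometry of short loops}
\begin{lemma}\label{lem:geom}
On $\cG$ we have $\sys X\gtrsim1$ and, uniformly in $x$ and $r$:
\begin{itemize}
\item[(i)] $\av{\#\{\gamma\ne1:d(x,\gamma x)\le r\}}\lesssim e^{r-L}$;
\item[(ii)] $W\lesssim1$, $\ \int_XW_x^2\lesssim1$, and $\av{\beta^2}\lesssim\av{\beta_1}\lesssim e^{-L}$;
\item[(iii)] $\int_{B(x,R+1)}\beta\lesssim1$ and $\int_{B(x,R+1)}\sum_{\gamma\ne1}e^{-2d(\gamma w,[w,x])}dw\lesssim e^{R/3}$.
\end{itemize}
In particular $|m-E_{\rm av}|\lesssim\av\beta\lesssim e^{-L/2}$.
\end{lemma}
\begin{proof}
Counting powers of the systole gives $\cN\gg1/\sys X$. Part (i) follows from the second term of $\cN$ if $r\le L$, and from the covering remark otherwise. Part (ii) is Cauchy--Schwarz with $\varpi^2=\Omega\varpi_1$ and $\int_\H\varpi_1\ll L$.

In (iii), the $\gamma$ with $d(x,\gamma x)>L$ contribute $\tO(e^{5R-L/2})$ to either integral. There are $\tO(1)$ other $\gamma$. For each of them, the ball lies in a box of side $2R+2$ in Fermi coordinates, so \eqref{eq:fermi} gives $\int_{B(x,R+1)}e^{-d(w,\gamma w)/2}dw\lesssim1$. This proves the first bound. Next, $2d(\gamma w,[w,x])\ge d(w,\gamma w)+d(x,\gamma w)-R-1$, and hence
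\[
e^{-2d(\gamma w,[w,x])}\ll e^{R/3}e^{-d(w,\gamma w)/3}e^{-d(x,\gamma w)/3}.
\]
Apply H\"older's inequality with exponents $\frac32$ and $3$, using $\int_{B(x,R+1)}e^{-d(\gamma^{-1}x,w)}dw\ll R$.
\end{proof}

\section{Local deformations and their properties}\label{sec:def}
We set up integration by parts on moduli space and solve the corresponding problem on $\H$. We then construct two vector fields, one adapted to $E(x,y)$ and one to its average.

\subsection{Integration by parts}
Consider the space of surfaces with marked points, or with a marked frame. A TT tensor $h$ differentiates functions on this space as follows. We move the metric along a path with TT velocity, hold points fixed, and transport unit vectors by $\dot\xi=-\frac12h\xi$. We denote the derivative by $D_h$. As $h$ is traceless, this transport preserves area and Liouville measure.

Let $(q_i)$ be an orthonormal frame of $T\cM_g$, parallel at the point considered. A field $Z=\sum Z_iq_i$, whose complex coefficients may depend on the marks, then has divergence $\dv Z=\sum D_{q_i}Z_i$. We write $Zf=\sum Z_iD_{q_i}f$. Integrating over the marks, we have
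\begin{equation}\label{eq:ibp}
\E\int\big(f\dv Z+Zf-f\,ZU\big)=0
\end{equation}
for locally Lipschitz $f$ and $Z$ which are, with their derivatives, of size $(N\cN)^{O(1)}$.

To justify this, note that $|D_hd(x,y)|\le d(x,y)\|h\|_\infty$. By the covering remark, $|D_h\cN|\ll L\cN\|h\|_\infty$ on all of $\cM_g$. The sets $\{\cN\le t\}$ are compact by Mumford's criterion. So we may cut off with a function of $\cN/t$ and let $t\to\infty$, and the factor $e^{-U}$ kills the error. Since also $|D_h\lambda_1|\le\lambda_1\|h\|_\infty$, on $\cG$ we have
\begin{equation}\label{eq:DU}
|D_hU|\lesssim\|h\|_\infty .
\end{equation}

Under $h$, the polar coordinates of a fixed point $x\in\H$ in a frame $\xi$ vary linearly in $h$, with
\begin{equation}\label{eq:polar}
\dot r=\frac12\int_{[w,x]}h(\partial_r,\partial_r),\qquad|\dot r|+|\dot\theta|\ll(1+r)\max_{[w,x]}(|h|+|\nabla h|).
\end{equation}
Indeed, the normal displacement $y$ of the geodesic solves $y''-y=O(|\nabla h|)$ and vanishes at both ends.

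For the identity frame let $h_{\rm id}:=4(dx_1^2-dx_2^2)$ in the disc model, and let $h_\xi$ be its image under $\xi$. It is a TT tensor on $\H$, and $h_{\rm id}(\partial_r,\partial_r)=\cosh^{-4}(r/2)\cos2\theta$. All its covariant derivatives are $O(e^{-2r})$. Our basic deformation is the Poincar\'e series
\[
V_\xi:=\sum_{\gamma\in\Gamma}h_{\gamma\xi}\in T_X\cM_g ,
\]
which is the classical Schiffer variation at $\xi$. By unfolding and the mean value property, $V_\xi=c_0\sum_iq_i(\xi,\xi)q_i$ for an absolute constant $c_0>0$. So $V$ is a field on the space of framed surfaces, and
\begin{equation}\label{eq:super}
\dv\int f(\xi)V_\xi\,d\xi=\int\big(V_\xi f(\xi)+f(\xi)\dv V(\xi)\big)d\xi .
\end{equation}

The next computation is of the kind used for Weil--Petersson curvature, cf.\ \cite{Tro92}. We write $f^\sharp(w):=\int_\H e^{-2d(w,p)}f(p)\,dp$.

\begin{lemma}\label{lem:div}
We have $|\dv V(\xi)|\ll\beta_1^\sharp(w)$. Consequently $\av{|\dv V|}\lesssim e^{-L}$, and the integral of $|\dv V|$ over the frames based in any ball of radius $R+1$ is $\tO(1)$.
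\end{lemma}
\begin{proof}
View a field $q$ of TT tensors as the function $q(\xi,\xi)$. Then $D_hq$ is the traceless tensor $\partial_tq-\frac12(hq+qh)$. Its TT projection defines a connection on $\cM_g$. This connection is metric because transport preserves Liouville measure, and torsion-free because $hq+qh$ is symmetric in $h,q$. It is therefore the Levi-Civita connection. Hence $\dv V=c_0\mathsf q(\xi,\xi)$, where $\mathsf q:=\sum_iD_{q_i}q_i$ is traceless and orthogonal to all TT tensors.

Differentiating the equation $\nabla^aq_{aj}=0$ in the direction $h$ gives
\[
\nabla^a(\partial_tq)_{aj}=h^{ab}\nabla_aq_{bj}+\tfrac12q^{ab}\nabla_jh_{ab}.
\]
For $q=h$ the first term on the right is $\nabla^a(h^2)_{aj}$. So $\nabla^a\mathsf q_{aj}=\frac14\nabla_j\mathsf b$, where $\mathsf b:=\sum_i|q_i|^2$. The traceless Hessian of a function $u$ is orthogonal to TT tensors and has divergence $-\frac12d(\Delta+2)u$. It follows that $\mathsf q$ is the traceless Hessian of $-\frac12(\Delta+2)^{-1}\mathsf b$.

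Now $\mathsf b(w)$ is a constant multiple of the mean of $V_\xi(\xi,\xi)$ over the frames at $w$. The term $\gamma=1$ is constant, and the rest is $O(\beta_1)$ with all its derivatives. The kernel of $(\Delta+2)^{-1}$ on $\H$ decays like $e^{-2r}$, so the first claim follows. The others follow from Lemma \ref{lem:geom}, since radial convolutions commute.
\end{proof}

\subsection{Identities on the hyperbolic plane}
Define the symmetric bilinear form
\[
[u,u']_\xi:=\int_\H h_\xi(\nabla u,\nabla u'),
\]
and omit the subscript when $\xi={\rm id}$. Since $D_h\Delta=\dv(h\nabla\,\cdot\,)$, unfolding gives
\begin{equation}\label{eq:VG}
V_\xi G(x,y)=[G_x,G_y]_\xi .
\end{equation}
Let $v=\dot r\partial_r+\dot\theta\partial_\theta$ be the vector field \eqref{eq:polar} for $\xi={\rm id}$ and $h=h_{\rm id}$. As $h_{\rm id}$ preserves curvature to first order, it is the Lie derivative of $\mathsf g$ along $v$. In particular $v$ is divergence-free. Also $vr=(\frac23+O(e^{-2r}))\cos2\theta$.

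\begin{lemma}\label{lem:plane}
For $x\ne y$,
\begin{align}
(v_x+v_y)Q(x,y)&=[Q_x,Q_y],\label{eq:P1}\\
(v_x+v_y)P(x,y)&=[Q_x,P_y]+[P_x,Q_y]+\tau[P_x,P_y].\label{eq:P2}
\end{align}
Moreover, for $y=(r,\theta)$,
\begin{equation}\label{eq:P3}
[Q_o,P_y]=-\frac2{3(1+s)}\,(P''-\coth r\,P')\cos2\theta ,
\end{equation}
and the same holds with $Q^*$ and $1-s$ in place of $Q$ and $s$.
\end{lemma}
\begin{proof}
Both sides of \eqref{eq:P1} solve $(\Delta_x-z)u=-\dv(h_{\rm id}\nabla Q_y)$. For large $\Re s$ they are square integrable, and so they agree. As $h_{\rm id}\in L^1$, the identity continues to $\Re s>0$. Subtracting it from the same identity for $Q^*=Q+\tau P$ gives \eqref{eq:P2}.

Now take $x=o$ in \eqref{eq:P1}, divide by $Q(r)$, and let $r\to\infty$. The function $Q_y/Q(r)$ tends to $e_\theta$, the $s$-th power of the Poisson kernel at $\theta$. The ball $B(y,1)$ contributes $O(e^{-2r})$, and elsewhere the integrand is dominated by a multiple of $|h_{\rm id}|$, apart from the integrable singularity at $o$. Thus $[Q_o,e_\theta]=-\frac23s\cos2\theta$.

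Let $\mathsf Hu:=(\nabla_{11}-\nabla_{22})u(o)$. For radial $f$ we have $\mathsf Hf_y=(f''-\coth r\,f')\cos2\theta$, whence $\mathsf He_\theta=s(s+1)\cos2\theta$. So $[Q_o,u]=-\frac2{3(1+s)}\mathsf Hu$ for every $u=e_\theta$, and therefore for their superposition $P_y$. The argument used only $\Re s>0$.
\end{proof}

We draw two consequences. First, by \eqref{eq:P3}, the equation $P''+\coth r\,P'+zP=0$, and \eqref{eq:tau},
\begin{align*}
[Q_o,P_y]-vP_o(y)&=\frac{2(1-s)}{3(1+s)}(P'+sP)\cos2\theta+O(e^{-2r})\\
&=\frac{1-s}{3\pi(1+s)}\,\frac{\cos2\theta}{Q(r)\sinh r}+O(e^{-2r}).
\end{align*}
Fix a bump $\chi_1\ge0$ supported in $[0,1]$. There is then $c_1=c_1(s,R)=O(1)$ such that
\begin{equation}\label{eq:psi}
\psi:=c_1\chi_1(r-R)Q(r)\cos2\theta\quad\text{satisfies}\quad\int\psi(y)\big([Q_o,P_y]-vP_o(y)\big)dy=1 .
\end{equation}
Note that $\psi$, $\partial_r\psi$ and $\partial_\theta\psi$ are $O(e^{-R/2})$.

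Second, subtracting the two versions of \eqref{eq:P3} gives
\[
[P_o,P_y]=\frac{2(1-2s)}{3\tau(1+s)(2-s)}(P''-\coth r\,P')\cos2\theta ,
\]
and $P''-\coth r\,P'\sim z(z+2)r^2/8$ as $r\to0$. So we may fix a radial bump $f_1$, and a radial bump times $\cos2\theta$ called $f_2$, both smooth and supported in a small ball about $o$, such that
\begin{equation}\label{eq:b}
b:=\iint f_1(x)f_2(y)[P_x,P_y]\,dx\,dy\quad\text{satisfies}\quad|b|\asymp1
\end{equation}
uniformly in $s$.

\subsection{Variation of the remainder}
Let $\bar k(r):=e^{-r/2}1_{r\le L+3}$. Summing over unit shells with \eqref{eq:area} gives
\begin{equation}\label{eq:conv}
|\nabla k_y|^\sharp(w)\ll\varpi(w,y),\qquad(\bar k_y^2)^\sharp(w)\ll\varpi_1(w,y).
\end{equation}
In particular $|[K_x,u]_\xi|\ll W(w,x)\|\nabla u\|_\infty$.

\begin{lemma}\label{lem:VE}
We have
\[
V_\xi E(x,y)=[K_x,E_y]_\xi+[E_x,K_y]_\xi+[E_x,E_y]_\xi+J_\xi(x,y),
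\]
where $|J_\xi(x,y)|\lesssim e^{-L/2}$ and $\int_{T^1X}|J_\xi(x,y)|\,d\xi\lesssim1$.
\end{lemma}
\begin{proof}
By continuity we may assume $x\neq y$ in $X$. By \eqref{eq:VG}, $J_\xi$ is the sum of $[k_{x'},k_{y'}]_\xi-\dot k(x',y')$ over all lifts $x',y'$. Here $\dot k=\frac12k'\int_{[x',y']}h_\xi(e,e)$, with $e$ the unit tangent, is the variation of $k(x',y')$ under $h_\xi$. Each of these two terms is
\begin{equation}\label{eq:J}
\ll\int_\H e^{-2d(w,p)}\,\bar k(x',p)\,\bar k(p,y')\,dp .
\end{equation}
This is immediate, except for the first term when $y'$ is close to $x'$. There, because $h_\xi$ is traceless, the singular part in a complex coordinate is $\Re\int\mu(p)(p-x')^{-1}(p-y')^{-1}$, where $\mu$ is compactly supported with $C^2$ norm $O(e^{-2d(w,x')})$. This is a difference quotient of the Cauchy transform of $\mu$, so it obeys the same bound.

Summing \eqref{eq:J} and integrating in $\xi$ gives $O(\int_XW_xW_y)=\tO(1)$, which is the second claim. For the first, suppose $d(w,x')>L$. Then $e^{-2d(w,p)}\bar k(x',p)\le e^{-L/2}e^{-3d(w,p)/2}$, and for each $p$ only $\tO(1)$ pairs contribute to \eqref{eq:J}. So these pairs give $\tO(e^{-L/2})$, as do those with $d(w,y')>L$. There remain $\tO(1)$ pairs. For each, we replace $k$ by $Q$ at a cost $O(e^{-L/2})$, since $\|k-Q\|_{C^1}\ll e^{-L/2}$. The summand then vanishes by \eqref{eq:P1}.
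\end{proof}

\subsection{The local field}
Let $x$ be a marked point, and let $u$ be a smooth function on $X$ depending on the marked surface. Define
\[
Z_x[u]:=\int_{T^1\H}\psi(\xi^{-1}x)\,u(w)\,V_\xi\,d\xi .
\]
\begin{lemma}\label{lem:stein}
As a tensor on $X$, $\|Z_x[u]\|_\infty\lesssim e^{-R/2}\|u\|_\infty$. Furthermore,
\begin{align*}
\dv Z_x[u]=u(x)&+\int\psi(\xi^{-1}x)\big(V_\xi u(w)-[K_w,u]_\xi\big)d\xi\\
&+\tO\big(e^{-R/6}\|u\|_\infty+e^{R/2}\|(\Delta-z)u\|_\infty\big).
\end{align*}
\end{lemma}
\begin{proof}
The first claim holds because $h_{\rm id}\in L^1$ and $B(x,R+1)$ covers $X$ with multiplicity $\tO(1)$. For the second we use \eqref{eq:super}. The term with $\dv V$ is $\tO(e^{-R/2}\|u\|_\infty)$ by Lemma \ref{lem:div}. By \eqref{eq:polar} and \eqref{eq:conv}, for $w\in B(x,R+1)$,
\begin{align*}
V_\xi\big(\psi(\xi^{-1}x)\big)&=(v\psi)(\xi^{-1}x)+\tO\Big(e^{-R/2}\sum_{\gamma\ne1}e^{-2d(\gamma w,[w,x])}\Big),\\
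[K_w,u]_\xi&=[Q_w,u]_\xi+O\big((\beta(w)+e^{-L/2})\|\nabla u\|_\infty\big).
\end{align*}
These errors are admissible by Lemma \ref{lem:geom}(iii), since $\|\nabla u\|_\infty\ll\|u\|_\infty+\|(\Delta-z)u\|_\infty$. It remains to evaluate
\[
\Theta u:=\int\big((v\psi)(\xi^{-1}x)\,u(w)+\psi(\xi^{-1}x)[Q_w,u]_\xi\big)d\xi .
\]
This functional is invariant under rotations about $x$, so we may replace $u$ by its radial average. Substituting $y=\xi^{-1}x$ and integrating $v$ by parts, \eqref{eq:psi} gives $\Theta P_x=1$. Lemma \ref{lem:ode} now gives $\Theta u=u(x)+\tO(e^{R/2}\|(\Delta-z)u\|_\infty)$.
\end{proof}

For a kernel $H$, and for $E$, define
\[
\cB H(x,y):=\int\psi(\xi^{-1}x)[H_w,K_y]_\xi\,d\xi,\qquad\sigma(x,y)^2:=e^{-R}\int_{B(x,R+1)}|E_y|^2 .
\]
Let $Z=Z_x[E_y]$, and assume $\Lambda\le N^{-1/20}$. Lemmas \ref{lem:VE} and \ref{lem:stein} give
\begin{equation}\label{eq:Zloc}
\dv Z=E(x,y)+\cB E(x,y)+\tO(e^{-R/6}\Lambda),\qquad\sup\big(|ZE|+|Z\overline E|\big)\lesssim\sigma(x,y)\,\Lambda .
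\end{equation}
For the second bound we used Cauchy--Schwarz in $\xi$ and $\int_{B(x,R+1)}W_{x'}^2\lesssim1$ for all $x'$.

The next lemma shows that $\cB H$ depends essentially only on $\av H$. For $d(x,y)\le\rho$ put
\[
\cA H(x,y):=\int\psi(\xi^{-1}x)\int_{B(w,\rho)}h_\xi(\nabla H_w,\nabla Q_y)\,d\xi .
\]
\begin{lemma}\label{lem:A}
Let $H$ be a $\Gamma$-invariant $C^1$ kernel, and write $\nabla H$ for its gradient in the second variable.
\begin{itemize}
\item[(i)] $|\cA H|\lesssim\sup_{d\le\rho}|\nabla H|$, and
\[
\cB H(x,y)=\sum_{d(x,\gamma y)\le\rho}\cA H(x,\gamma y)+\tO(e^{-\rho/2}\|\nabla H\|_\infty).
\]
\item[(ii)] On $\Gamma\backslash\{(x,y):d(x,y)\le\rho\}$ we have $\|\cA(H-\av H)\|_q\lesssim e^{-R/8q}\|\nabla H\|_q$ for $q\ge2$.
\item[(iii)] If $d(x,y)\le\rho$, then $\av{|\cB H(x,y)-\cA\av H(x,y)|}\lesssim e^{-\rho/2}\|\nabla H\|_\infty$. Here $H$ may take values in a Hilbert space.
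\item[(iv)] $\cA P=-P+\tO(e^{-\rho/2}+|\tau|e^{R/2})$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By \eqref{eq:area}, $e^{-R/2}\int_{B(x,R+1)}e^{-d(w,y)/2}dw\ll Re^{-d(x,y)/2}$. By \eqref{eq:conv}, the term of $\cB H$ coming from $k_{\gamma y}$ is thus $\tO(e^{-d(x,\gamma y)/2}\|\nabla H\|_\infty)$, even with absolute values inside. There are $\tO(1)$ terms with $d(x,\gamma y)\le L$, and the others total $\tO(e^{3R-L/2}\|\nabla H\|_\infty)$. Restricting the inner integral to $d(w,p)>\rho$ gains a factor $e^{-\rho/2}$. On the remaining range, $k=Q$.

(ii) Parametrise pairs of points by a frame and a distance $t\le\rho$. At distance $t$, the function $\cA H$ is an integral, against $\sinh t'\,dt'$ over $t'\le\rho$, of convolutions as in \eqref{eq:mix}. They are applied to the two components of $\nabla H$ at distance $t'$. As $d(p,y)\ge R-2\rho$ for $p\in B(w,\rho)$, the convolution kernels are $O(e^{\rho-R})$. Their supports have volume $O(e^R)$, so their $L^{8/7}$ norms are $O(e^{\rho-R/8})$.

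Consider the linear map which subtracts the means of the components and then applies these convolutions. By \eqref{eq:mix} its norm on $L^2$ is $O(e^{2\rho-R/8})=O(e^{-R/16})$. By the proof of (i), its norm on $L^\infty$ is $\tO(1)$. Now interpolate.

(iii) The same argument at fixed $t$ gives $\av{|\cA(H-\av H)(x,y)|^2}^{1/2}\ll e^{-R/16}\|\nabla H\|_\infty$. In (i), the mean number of terms with $\gamma\ne1$ is $\tO(e^{2\rho-L})$, by Lemma \ref{lem:geom}(i).

(iv) Up to $\tO(e^{-\rho/2})$, $\cA P$ is the radial kernel $u(x,y)=\int\psi(\xi^{-1}x)[P_w,Q_y]_\xi\,d\xi$. We have
\[
(\Delta_y-z)u=-\int\psi(\xi^{-1}x)\dv(h_\xi\nabla P_w)(y)\,d\xi=O(e^{-R/2}).
\]
By \eqref{eq:P2} and \eqref{eq:psi}, $u(x,x)=\int\psi(y)[P_o,Q_y]\,dy=-1+O(|\tau|e^{R/2})$. Apply Lemma \ref{lem:ode}.
\end{proof}

\subsection{The global field}
Write $f_i^\xi:=f_i\circ\xi^{-1}$, and let kernels act on these functions by integration over $\H$. Define a field $Z^*$ on $\cM_g$ by
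\[
\Phi(\xi):=\iint f_1^\xi(x)f_2^\xi(y)\,G(x,y)\,dx\,dy,\qquad Z^*:=\frac1N\int_{T^1X}\Phi(\xi)V_\xi\,d\xi .
\]
Radial kernels contribute nothing to $\Phi$, by symmetry. Hence
\begin{equation}\label{eq:Phi}
\Phi(\xi)=\iint f_1^\xi f_2^\xi\,E+O(\beta(w)).
\end{equation}
\begin{lemma}\label{lem:global}
If $\Lambda\le N^{-1/20}$, then $\|Z^*\|_\infty\lesssim N^{-1}$, $\ \sup(|Z^*E|+|Z^*\overline E|)\lesssim\Lambda^3+N^{-1}$, and
\[
\dv Z^*=-b\tau m+\av{[Ef_1^\xi,Ef_2^\xi]_\xi}+\tO(\Lambda e^{-L/2}).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Phi}, $|\Phi|\lesssim1$ and $\av{|\Phi|^2}\lesssim\Lambda^2$. The first two claims follow, using Lemma \ref{lem:VE} and the bound $\tO(1/N)$ for the mean square of $W_x$.

By \eqref{eq:super} and Lemma \ref{lem:div}, $\dv Z^*=\av{V\Phi}+\tO(e^{-L})$. By \eqref{eq:polar}, $V_\xi f_i^\xi=(vf_i)^\xi+O(\beta_1(w))$, and this error also averages to $\tO(e^{-L})$. We now use \eqref{eq:VG} and expand $G=Q+G^\circ$. The terms without $G^\circ$ cancel by \eqref{eq:P1}.

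The terms linear in $G^\circ$ average to $\Theta^*\av{G^\circ}$, where
\[
\Theta^*H:=\iint(vf_1\otimes f_2+f_1\otimes vf_2)H+[Qf_1,Hf_2]+[Hf_1,Qf_2].
\]
The measure $(\Delta-z)\av{G^\circ}$ is the average of the unit masses at the points $\gamma x$, $\gamma\neq1$. Lemmas \ref{lem:ode} and \ref{lem:geom}(i), with the systole bound, show that $\av{G^\circ}-mP$ and its derivative are $\tO((1+r)e^{-L})$. By \eqref{eq:P2}, $\Theta^*P=-b\tau$. So the linear terms give $-b\tau m+\tO(e^{-L})$.

The quadratic term is $\av{[G^\circ f_1^\xi,G^\circ f_2^\xi]_\xi}$. We have $|\nabla(G^\circ-E)f_i^\xi|\ll e^{-L/2}+\sum_{\gamma\ne1}\bar k_{\gamma w}$. By \eqref{eq:conv}, the integral of its square against $|h_\xi|$ is $\tO(e^{-L}+\beta_1(w))$. By Cauchy--Schwarz, replacing $G^\circ$ by $E$ costs $\tO(\Lambda e^{-L/2})$.
\end{proof}

\section{The local law}\label{sec:local}
This section proves Proposition \ref{prop:local}. Throughout, $z$ lies on the segment \eqref{eq:line}, so that
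\[
|\tau|\asymp\sqrt\kappa,\qquad|\Im s|\ll\eta/\sqrt\kappa\le\Psi,\qquad(N\sqrt\kappa)^{-1}\le\Psi^2 .
\]
Since $k$ is real for real $s$, we have $|\Im K(y,y)|\lesssim|\Im s|$. Also $\int_X|G_y|^2=\Im G(y,y)/\eta$. Hence
\begin{equation}\label{eq:ward}
\Im G(y,y)\lesssim\Lambda+\Psi,\qquad\frac1N\int_X|E_y|^2\lesssim\Psi(\Lambda+\Psi).
\end{equation}
We deduce the proposition from two lemmas, in which $\Lambda_*$ is a deterministic level.

\begin{lemma}\label{lem:avg}
If $\Psi\le\Lambda_*\le N^{-1/15}$, then
\[
|E_{\rm av}|^2\,1_{\Lambda\le\Lambda_*}\prec\frac{\Lambda_*^3+N^{-1}}{\sqrt\kappa}+\Lambda_*e^{-L/2}.
\]
\end{lemma}
\begin{lemma}\label{lem:gap}
Let $0<\nu\le\eps$ and $N^\nu\Psi\le\Lambda_*\le\min(N^{-1/12},N^{-\nu}\sqrt\kappa)$. Then $\Lambda\notin[\Lambda_*,2\Lambda_*]$ is overwhelming, uniformly in $z$ and $\Lambda_*$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
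At $\kappa=0.16$ we have $s=0.9+O(\eta)$. For $\lambda\ge0.16$ one has $|P^\lambda(r)|\ll e^{-r/5}$, and so $\hat k_0(\lambda)\ll e^{-L/10}(1+\lambda)^{-4}$. The term $j=0$ in \eqref{eq:Espec} is $O(e^{L/10}/N)$. By \eqref{eq:crude}, $\Lambda\lesssim N^{-0.09}$ at this end of the segment.

On $\cG$ the function $\Lambda$ is $N^C$-Lipschitz along the segment. Apply Lemma \ref{lem:gap} on a polynomially fine net of $z$, and to dyadic levels. With overwhelming probability, for all $z$ at once, $\Lambda(z)$ avoids the nonempty interval
\[
\big[\,2N^\nu\Psi,\ \tfrac12\min(N^{-1/12},N^{-\nu}\sqrt\kappa)\,\big].
\]
It starts below this interval, so by continuity it stays below. Thus $\Lambda\prec\Psi$, and \eqref{eq:ward} bounds $\Im G$.

For $\kappa\ge N^{-2/3+6\eps}$, Lemma \ref{lem:avg} now gives $E_{\rm av}\prec N^{-\eps/2}\Psi$. Hence $\Im M\le|m|+O(\eta/\sqrt\kappa)\prec N^{-\eps/2}\Psi$. An eigenvalue within $\eta$ of $\Re z$ would force $\Im M\ge\Psi/2$. Since $\lambda_1\ge0.16$ on $\cG$, a union bound over a net gives the last claim.
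\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:avg}]
Fix an even $n$, a large $D$ and a small $\nu>0$. Apply \eqref{eq:ibp} to $Z^*$ and
\[
f=\vartheta\,\overline{E_{\rm av}}\,|E_{\rm av}|^{n-2},\qquad\vartheta:=\min(1,\Lambda_*/\Lambda)^\alpha .
\]
If the constant $\alpha$ is large enough, the region $\Lambda>N^\nu\Lambda_*$ contributes $O(N^{-D})$. Elsewhere, Lemma \ref{lem:global} gives $\dv Z^*=-b\tau E_{\rm av}+\tO(\Lambda^2+|\tau|e^{-L/2})$. It also bounds the derivatives of $E_{\rm av}$, $\overline{E_{\rm av}}$ and $\Lambda$ by $\tO(\Lambda^3+N^{-1})$. Since $|E_{\rm av}|\le\Lambda$, we obtain with \eqref{eq:DU}
\[
\E[\vartheta|E_{\rm av}|^n]\lesssim N^{3\nu}\Big(\frac{\Lambda_*^3+N^{-1}}{\sqrt\kappa}+\Lambda_*e^{-L/2}\Big)\E[\vartheta|E_{\rm av}|^{n-2}]+N^{1-D}.
\]
H\"older's and Markov's inequalities finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
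Fix a large $D$ and a large even $n_0$. Let $Y:=E/\Lambda$, so that $|Y|\le1$. Put
\[
\vartheta:=\min(\Lambda/\Lambda_*,\Lambda_*/\Lambda)^\alpha,\qquad I_n:=\E\Big[\vartheta\iint_{X\times X}|Y|^n\Big].
\]
For even $42\le n\le n_0$, apply \eqref{eq:ibp} with two marked points to $Z_x[E_y]$ and $f=\vartheta\Lambda^{-1}\overline Y|Y|^{n-2}$. If $\alpha$ is large enough, then up to $O(N^{-D})$ only the region $N^{-\nu/10}\le\Lambda/\Lambda_*\le N^{\nu/10}$ contributes. In it, by Lemma \ref{lem:avg} and \eqref{eq:ward}, we may assume
\begin{equation}\label{eq:means}
|E_{\rm av}|+\sup_y\Big(\frac1N\int_X|E_y|^2\Big)^{1/2}\le N^{-\nu/5}\Lambda .
\end{equation}
There we also have $\sup|Y|\ge\frac12$ and $|\nabla Y|\ll1$, so $\|Y\|_q\gtrsim1$ for each fixed $q$. Norms here are on $X\times X$ with the product of areas. For $q\ge40$, elliptic regularity and \eqref{eq:Espec} then give
\[
\|\nabla Y\|_q\lesssim\|Y\|_q+N^{2/q-1/20}\lesssim\|Y\|_q .
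\]
By \eqref{eq:Zloc} and \eqref{eq:DU}, with the expectation restricted to this region,
\begin{equation}\label{eq:In}
I_n\lesssim\E\Big[\vartheta\iint|Y|^{n-2}\big(|\cB Y|+\sigma/\Lambda+e^{-R/6}\big)\Big]+N^{-D}.
\end{equation}

We claim that, for some $c=c(\nu)>0$ and every fixed $q\ge40$,
\begin{equation}\label{eq:split}
|\cB Y|+\sigma/\Lambda\lesssim N^{-c}+Y_1,\qquad\text{where }\ \|Y_1\|_q\lesssim e^{-R/8q}\|Y\|_q .
\end{equation}
For $\cB Y$, use Lemma \ref{lem:A}(i) and (ii). The contribution of the mean is $|\cA\av E|\lesssim|E_{\rm av}|+e^{-L/2}$ by Lemma \ref{lem:ode}, and it is controlled by \eqref{eq:means}. The space of pairs in Lemma \ref{lem:A}(ii) covers $X\times X$ with multiplicity $\tO(1)$, so we may pass between the two norms.

Next, $\sigma(\cdot,y)^2$ is the convolution of $|E_y|^2$ with a function of $L^1$ norm $O(1)$ and $L^{8/7}$ norm $O(e^{-R/8})$. The mean of $|E_y|^2$ is controlled by \eqref{eq:means}. By \eqref{eq:mix} and interpolation, the mean-zero part is contracted in $L^{q/2}(X)$ by a factor $O(e^{-R/2q})$. This proves \eqref{eq:split}.

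Insert \eqref{eq:split} in \eqref{eq:In}, and use H\"older's inequality with $q=n-1$. As $|Y|\le1$,
\[
I_n\lesssim N^{-c'/n}I_{n-2}+N^{-D},
\]
with $c'>0$ depending only on $\nu$. Now $I_{40}\le N^2$, and $\sum1/n$ diverges. So $I_{n_0}\lesssim N^{-D}$, provided $n_0$ was chosen large in terms of $D$ and $\nu$. On the other hand, $I_{n_0}\gtrsim\P(\cG\cap\{\Lambda_*\le\Lambda\le2\Lambda_*\})$.
\end{proof}

\section{Asymptotics of the variance}\label{sec:var}
We now compute the covariance of $E$ in the window
\[
\cD_\delta:=\{z:\ |z-\tfrac14|\le N^{-2/3+\delta},\ |\Im z|\ge N^{-2/3-\delta}\},
\]
and deduce Proposition \ref{prop:loop}. When using Cauchy's formula we enlarge $\delta$ by a constant factor without comment. Let $z_\eps=s_\eps(1-s_\eps)$ be the endpoint of \eqref{eq:line} nearest to $\frac14$.

\subsection{Bounds in the window}
\begin{lemma}\label{lem:window}
Let $0<\delta\le\eps$ be small. With overwhelming probability, for all $z\in\cD_\delta$ we have $E_z-E_{z_\eps}=\sum_je_j\,\phi_j\otimes\phi_j$, where
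\begin{equation}\label{eq:dom}
\sup_x\sum_j|e_j|\big(\phi_j(x)^2+|\nabla\phi_j(x)|^2\big)\le N^{-1/3+C\eps}.
\end{equation}
Moreover $\Lambda(z)+|M(z)|\le N^{-1/3+C\delta}$, and
\begin{equation}\label{eq:VM}
V_\xi M(z)=\frac1N\,\partial_z\!\int_\H h_\xi(\nabla_1,\nabla_2)E_z(p,p)\,dp+\tO\big(N^{-2/3+\delta}\beta^\sharp(w)+e^{-L}\big).
\end{equation}
In particular $|V_\xi M(z)|\le N^{-2/3+C\delta}$.
\end{lemma}
\begin{proof}
We have $|s-s_\eps|\ll N^{-1/3+2\eps}$. By Proposition \ref{prop:local} we may assume $\lambda_1\ge\frac14-N^{-1/2}$. Then $|P^{\lambda_j}(r)|\lesssim e^{-r/2}$ for $j\ge1$ and $r\le L+1$. For $\lambda_j\ge1$, \eqref{eq:Espec} gives $|e_j|\lesssim|s-s_\eps|\lambda_j^{-4}$, and we use \eqref{eq:crude}. For $\lambda_j<1$ we have $|\nabla\phi_j(x)|^2\ll\int_{B(x,1)}\phi_j^2$, and
\[
e_j=\Big(\frac1{\lambda_j-z}-\frac1{\lambda_j-z_\eps}\Big)-\int_\H(k_z-k_{z_\eps})P^{\lambda_j}.
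\]
The bracket is at most $N^{C\eps}\Im(\lambda_j-z_\eps)^{-1}$ in modulus, so its contribution is controlled by $\Im G_{z_\eps}(x,x)$. The integral is $\tO(|s-s_\eps|)$ for $j\ge1$. For $j=0$ it is $\tO(|s-s_\eps|e^{L/2})$, while $\phi_0^2=1/N$. This proves \eqref{eq:dom}. The case $\eps=\delta$ bounds $\Lambda$, and hence $M$.

For \eqref{eq:VM}, first note that $M(-6)$ is a constant plus the average of $\sum_{\gamma\ne1}Q(x,\gamma x)$ at $s=3$. So $V_\xi M(-6)\lesssim\av{\beta_1}\lesssim e^{-L}$. Next,
\[
V_\xi\Tr(G_z-G_{-6})=\int_\H h_\xi(\nabla_1,\nabla_2)(G_z^2-G_{-6}^2)(p,p)\,dp .
\]
The kernel $G_z^2-G_{-6}^2-\partial_zE_z$ is the periodisation of a radial $C^2$ kernel, whose derivatives of order $\le2$ are $\tO(|z-\frac14|^{-1/2}\varpi)$. Its term $\gamma=1$ contributes nothing because $h_\xi$ is traceless, and the other terms give the stated error. The last claim follows from Cauchy's estimate.
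\end{proof}

\subsection{The variance}
Put
\[
t(z,z'):=\frac1{N^2}\sum_j\frac1{(\lambda_j-z)(\lambda_j-z')}=\frac1N\,\frac{M(z)-M(z')}{z-z'},\qquad P_{il}:=P^z(x_i,x_l).
\]
\begin{proposition}\label{prop:wick}
There is $c>0$ such that the following holds for every $n$ and all small enough $\delta$. Let $z,z'\in\cD_\delta$, and let $F$ be a product of at most $n$ factors $N^{1/3}M(z_j)$ with $z_j\in\cD_\delta$. Then
\[
\E\Big[F\Big(\av{E_z(x_1,x_2)E_{z'}(x_3,x_4)}-m(z)m(z')P_{12}P_{34}-t(z,z')(P_{13}P_{24}+P_{14}P_{23})\Big)\Big]
\]
and its derivatives of order $\le2$ in $(x_1,\dots,x_4)$ are $O(N^{-2/3-c})$ on $B(o,\rho/3)^4$.
\end{proposition}
When the four points coincide, the spatial covariance is $2t(z,z')$. This is the value obtained by replacing the $\phi_j(x)$ with independent Gaussians of variance $1/N$. The proposition is thus a counterpart, at the scale of the level spacing, of the variance formula of \cite{Mer26}.

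\begin{proof}
Fix a small absolute $\eps>0$, and then take $\delta$ small in terms of $\eps$ and $n$. Primes refer to $z'$, and $\approx$ denotes equality up to $O(N^{-2/3-c})$. We work on the event of Lemma \ref{lem:window}, with $\Lambda(z_\eps)\le N^{-1/3-\eps/2}$, and we take $x_i\in B(o,\rho/2)$.

\emph{Step 1: integration by parts.} On surfaces with a marked frame $\omega$, write $x_i$ for $\omega x_i$. Apply \eqref{eq:ibp} to $Z=Z_{x_1}[E_{x_2}]$ and $f=FE'(x_3,x_4)$.

The points $x_i$ are now attached to the frame, so they move under $V_\xi$. By \eqref{eq:polar}, their speed is $\tO(e^{\rho/2})$ times the maximum of $|V_\xi|+|\nabla V_\xi|$ on $[\omega o,x_i]$. This maximum has integral $\tO(1)$ over the frames based in $B(x_1,R+1)$. The motion therefore changes $\dv Z$ by $\tO(e^{(\rho-R)/2}\Lambda)$, and $Z(E'(x_3,x_4))$ by $\tO(e^{(\rho-R)/2}\Lambda\Lambda')$. Both are negligible.

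So are the terms with $ZU$, by \eqref{eq:DU}, and with $ZF\ll e^{R/2}\Lambda N^{-1/3+Cn\delta}$. By \eqref{eq:Zloc} and Lemma \ref{lem:VE},
\begin{equation}\label{eq:three}
\E\big[F\av{E(x_1,x_2)E'(x_3,x_4)+\cB E(x_1,x_2)E'(x_3,x_4)+\Upsilon_{34}+\Upsilon_{43}}\big]\approx0,
\end{equation}
where
\[
\Upsilon_{il}:=\int\psi(\xi^{-1}x_1)\,E(w,x_2)\,[K_{x_i},E'_{x_l}]_\xi\,d\xi .
\]
Here we replaced $K'$ by $K$, which is allowed since $|s-s'|\ll N^{-1/3+\delta}$.

\emph{Step 2: the term with $\cB E$.} By Lemma \ref{lem:ode}, $\av E-mP$ and $\av{E'}-m'P$ are $\tO(e^{-L/2})$ in $C^1$ for $r\le\rho$. By Lemma \ref{lem:A}(iii) and (iv),
\[
\av{\cB E(x_1,x_2)E'(x_3,x_4)}\approx\cA\av E(x_1,x_2)\,\av{E'}(x_3,x_4)\approx-mm'P_{12}P_{34}.
\]

\emph{Step 3: the terms $\Upsilon$.} As a bilinear form in $E$ and $E'$, $\Upsilon_{34}$ is $\tO(\|E\|_\infty\|\nabla E'\|_\infty)$. We may therefore subtract $E_{z_\eps}$ from both kernels, at a cost $N^{-2/3-\eps/2+C\delta}$. With the coefficients of Lemma \ref{lem:window}, define the $\ell^2$-valued kernel
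\[
H(x,y):=\Big(\sqrt{e_i}\sqrt{e'_j}\,\phi_i(x)\phi_j(y)\Big)_{i,j}.
\]
By \eqref{eq:dom}, $|H|+|\nabla H|\le N^{-1/3+C\eps}$. After the subtraction, $\Upsilon_{34}$ is the bilinear product $\cB H(x_1,x_3)\cdot H(x_2,x_4)$. For $\eps$ small, the factor $e^{-\rho/2}$ in Lemma \ref{lem:A}(iii) beats $N^{2C\eps}$. Hence
\[
\av{\Upsilon_{34}}\approx\cA\av H(x_1,x_3)\cdot\av H(x_2,x_4)=\frac1{N^2}\sum_je_je_j'\,\cA P^{\lambda_j}(x_1,x_3)\,P^{\lambda_j}(x_2,x_4).
\]

The three sums
\[
\frac1{N^2}\sum_j|e_j|^2,\qquad\frac1{N^2}\sum_j|(\lambda_j-z)e_j|^2,\qquad\frac1{N^2}\sum_j\Big|e_j-\frac1{\lambda_j-z}\Big|^2
\]
are the mean squares on $X\times X$ of $E-E_{z_\eps}$, $(\Delta-z)(E-E_{z_\eps})$ and $K+E_{z_\eps}$. They are thus $O(N^{-2/3+C\delta})$, $\tO(e^{-L})$ and $O(N^{-2/3-\eps})$, and likewise for $z'$.

Since $|P^{\lambda_j}|\le1$, Lemma \ref{lem:ode} gives $P^{\lambda_j}-P=\tO(|\lambda_j-z|)$ in $C^1$ for $r\le\rho$. By Cauchy--Schwarz we may replace $P^{\lambda_j}$ by $P$, and then $N^{-2}\sum e_je_j'$ by $t(z,z')$. Lemma \ref{lem:A}(iv) now gives $\av{\Upsilon_{34}}\approx-tP_{13}P_{24}$. In the same way $\av{\Upsilon_{43}}\approx-tP_{14}P_{23}$.

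Inserting Steps 2 and 3 in \eqref{eq:three} proves the bound without derivatives. The third derivatives of the expression in the proposition are $O(N^{-2/3+C(n+1)\delta})$, by \eqref{eq:Espec}. Interpolation bounds the first and second derivatives, with a smaller $c$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loop}}
Let $z_j:=\frac14-\zeta_j/T$ and $z:=z_1$. Apply \eqref{eq:ibp} to $Z^*$ and $F=\prod_{j\ge2}N^{1/3}M(z_j)$. The term with $Z^*U$ is negligible. In the integrals against $h_\xi$ below, the region $d(w,p)>\rho/3$ has mass $O(e^{-\rho/3})$ and is also negligible. On the remaining region we use Proposition \ref{prop:wick}.

The quadratic term of Lemma \ref{lem:global} is
\[
\iiint f_1(x)f_2(y)\,h_{\rm id}(\nabla_p,\nabla_{p'})\av{E(x,p)E(y,p')}\Big|_{p'=p}\,dp\,dx\,dy .
\]
The pairing which contains $P(p,p')$ vanishes, because $h_{\rm id}$ is traceless. Each of the other two gives the constant $b$ of \eqref{eq:b}. Hence
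\[
\E[F\dv Z^*]=b\,\E\big[F\big(m^2-\tau m+t(z,z)\big)\big]+O(N^{-2/3-c}).
\]

By \eqref{eq:Phi}, \eqref{eq:VM} and Lemma \ref{lem:geom}(ii), up to $O(N^{-1-c})$ the derivative $Z^*M(z')$ equals
\[
\frac1N\,\partial_{z'}\iiint f_1(x)f_2(y)\,h_{\rm id}(\nabla_p,\nabla_{p'})\av{E_z(x,y)E_{z'}(p,p')}\Big|_{p'=p}\,dp\,dx\,dy .
\]
In expectation against the other factors of $F$, this triple integral equals $2b\,t(z,z')+O(N^{-2/3-c})$. The error is holomorphic in $z'$, so differentiating it costs a factor $N^{2/3+C\delta}$. Dividing by $b$, we obtain
\[
\E\Big[F\big(m^2-\tau m+t(z,z)\big)+\frac2N\sum_{j\ge2}\partial_{z_j}t(z,z_j)\,\frac{\partial F}{\partial M(z_j)}\Big]=O(N^{-2/3-c}).
\]

Multiply by $(N/T)^2\asymp N^{2/3}$. By \eqref{eq:M},
\[
\frac{N^2}{T^2}(m^2-\tau m)=S(\zeta_1)^2-\zeta_1+O(N^{-1/3+C\delta}),\qquad\frac{N^2}{T^2}\,t(z,z_j)=\frac{S(\zeta_1)-S(\zeta_j)}{\zeta_1-\zeta_j}.
\]
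Moreover $\partial_{z_j}=-T\partial_{\zeta_j}$ and $\partial/\partial M(z_j)=-(N/T)\,\partial/\partial S(\zeta_j)$. As $F$ is a fixed nonzero multiple of $\prod_{j\ge2}S(\zeta_j)$, this gives $\E\mathcal L_n(S)=O(N^{-c})$. \qed

\appendix
\section{Gaussian behaviour of eigenfunctions}\label{app}
The local field also gives Stein's characterisation of the Gaussian law for the eigenfunctions themselves.

\begin{proof}[Proof of Theorem \ref{thm:berry}]
Let $\vartheta$ be a smooth function of $(a_1,\dots,a_{n+1})$, compactly supported in $\{a_1>\dots>a_{n+1}\}$. On its support, the functions $u_j:=\pm\sqrt N\phi_j$, $1\le j\le n$, depend smoothly on the surface, once we pass to the cover given by the signs. Let $G^{(j)}:=\sum_{i\ne j}(\lambda_i-\lambda_j)^{-1}\phi_i\otimes\phi_i$. First-order perturbation theory gives
\[
V_\xi u_j(x)=[G_x^{(j)},u_j]_\xi,\qquad V_\xi a_i=T[\phi_i,\phi_i]_\xi .
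\]

Take $z=z_\eps$ with $\eps$ small. On the support of $\vartheta$, Proposition \ref{prop:local} gives $\sqrt N\|\phi_i\|_{C^2}\le N^{C\eps}$ for $1\le i\le n+1$, with overwhelming probability. The eigenvalues of $G^{(j)}-G_z$ are at most $N^{C\eps}\Im(\lambda_i-z)^{-1}$ in modulus, so $\sup|G^{(j)}-K|\le N^{-1/3+C\eps}$. Integration by parts gives $|[u,u_j]_\xi|\ll\|u\|_\infty\|u_j\|_{C^2}$. Therefore
\[
V_\xi u_j(x)=[K_x,u_j]_\xi+O(N^{-1/3+C\eps}),\qquad V_\xi a_i=O(N^{-1/3+C\eps}).
\]

Fix finitely many points $x_l\in\H$, attached to a marked frame. Their motion is negligible, as in Step 1 of the proof of Proposition \ref{prop:wick}. For $Z=Z_{x_l}[u_j]$, Lemma \ref{lem:stein} and the last display give
\[
\dv Z=u_j(x_l)+o(1),\qquad Zu_i(x_{l'})=\cB(u_j\otimes u_i)(x_l,x_{l'})+o(1),
\]
and $Z\vartheta$ and $ZU$ are $o(1)$. We have $\av{u_j\otimes u_i}=\delta_{ij}P^{\lambda_j}$. By Lemma \ref{lem:A}(iii) and (iv), $Zu_i(x_{l'})=-\delta_{ij}P^{1/4}(x_l,x_{l'})+o(1)$ in mean over the frame.

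Apply \eqref{eq:ibp} to $f=\vartheta\exp(i\sum_{j,l}t_{jl}u_j(x_l))$, and let $\hat\mu(t):=\E\av f$. Locally uniformly in $t$,
\[
\partial_{t_{jl}}\hat\mu(t)=-\sum_{l'}P^{1/4}(x_l,x_{l'})\,t_{jl'}\,\hat\mu(t)+o(1).
\]
Integrating along rays,
\[
\hat\mu(t)=\E[\vartheta]\exp\Big(-\frac12\sum_{j,l,l'}P^{1/4}(x_l,x_{l'})\,t_{jl}t_{jl'}\Big)+o(1).
\]
By Theorem \ref{thm:main}, and because the Airy$_1$ points are distinct, we can choose $0\le\vartheta\le1$ with $\lim\E[\vartheta]$ arbitrarily close to $1$. This identifies the joint finite-dimensional limits. As $n$ and $\vartheta$ are arbitrary, it also gives independence from the Airy$_1$ process. Tightness in $C^\infty(\H)$ follows from $\av{u_j^2}=1$ and elliptic regularity.
\end{proof}

\begin{thebibliography}{NWX23}
\bibitem[ABL18]{ABL} M. Abert, N. Bergeron and E. Le Masson. Eigenfunctions and random waves in the Benjamini--Schramm limit. arXiv:1810.05601.
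\bibitem[AM24]{AM24} N. Anantharaman and L. Monk. A Moebius inversion formula to discard tangled hyperbolic surfaces. arXiv:2401.01601.
\bibitem[AM25]{AM25} N. Anantharaman and L. Monk. Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II. arXiv:2502.12268.
\bibitem[BS19]{BS19} \'A. Backhausz and B. Szegedy. On the almost eigenvectors of random regular graphs. \emph{Ann. Probab.} \textbf{47} (2019).
\bibitem[Ber77]{Ber77} M. V. Berry. Regular and irregular semiclassical wavefunctions. \emph{J. Phys. A} \textbf{10} (1977).
\bibitem[BH26]{BH26} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem[BMP22]{BMP22} P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} \textbf{390} (2022).
\bibitem[ESY09]{ESY09} L. Erd\"os, B. Schlein and H.-T. Yau. Local semicircle law and complete delocalization for Wigner random matrices. \emph{Comm. Math. Phys.} \textbf{287} (2009).
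\bibitem[GN10]{GN10} A. Gorodnik and A. Nevo. \emph{The ergodic theory of lattice subgroups}. Princeton University Press, 2010.
\bibitem[He+26]{H+26} Y. He, W. Hide, D. Macera, J. Thomas, Y. Wu and H. Zhang. Nearly optimal spectral gaps for random hyperbolic surfaces with not many cusps. arXiv:2612.03584.
\bibitem[HHY25]{HHY25} Y. He, J. Huang and H.-T. Yau. Gaussian waves and edge eigenvectors of random regular graphs. arXiv:2502.08897.
\bibitem[HMT25]{HMT25} W. Hide, D. Macera and J. Thomas. Spectral gap with polynomial rate for Weil--Petersson random surfaces. arXiv:2508.14874.
\bibitem[HM23]{HM23} W. Hide and M. Magee. Near optimal spectral gaps for hyperbolic surfaces. \emph{Ann. of Math.} \textbf{198} (2023).
\bibitem[HMY24]{HMY24} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
\bibitem[KT26]{KT26} E. Kim and Z. Tao. Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces. arXiv:2603.01127.
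\bibitem[LW24]{LW24} M. Lipnowski and A. Wright. Towards optimal spectral gaps in large genus. \emph{Ann. Probab.} \textbf{52} (2024).
\bibitem[Mer26]{Mer26} D. Meriaz. Local Weyl law and length-minimising loops on hyperbolic surfaces. arXiv:2607.24060.
\bibitem[Mir07]{Mir07} M. Mirzakhani. Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces. \emph{Invent. Math.} \textbf{167} (2007).
\bibitem[Mir13]{Mir13} M. Mirzakhani. Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus. \emph{J. Differential Geom.} \textbf{94} (2013).
\bibitem[Mon26]{Mon26} L. Monk. Typical hyperbolic surfaces have an optimal spectral gap. arXiv:2601.15157.
\bibitem[MT22]{MT22} L. Monk and J. Thomas. The tangle-free hypothesis on random hyperbolic surfaces. \emph{Int. Math. Res. Not.} (2022).
\bibitem[NWX23]{NWX23} X. Nie, Y. Wu and Y. Xue. Large genus asymptotics for lengths of separating closed geodesics on random surfaces. \emph{J. Topol.} \textbf{16} (2023).
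\bibitem[Rud23]{Rud23} Z. Rudnick. GOE statistics on the moduli space of surfaces of large genus. \emph{Geom. Funct. Anal.} \textbf{33} (2023).
\bibitem[Tro92]{Tro92} A. J. Tromba. \emph{Teichm\"uller theory in Riemannian geometry}. Birkh\"auser, 1992.
\bibitem[WX22]{WX22} Y. Wu and Y. Xue. Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$. \emph{Geom. Funct. Anal.} \textbf{32} (2022).
\end{thebibliography}
\end{document}
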